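# Direct and inverse theorems on convergence rates in homogenization of Stokes and elliptic systems in rough domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the convergence rate in periodic homogenization depends on the domain. For symmetric coefficients and $0<\gamma<1$, the rate $O(\varepsilon^\gamma)$ in $L^2$ holds if and only if the homogenized solutions, extended by zero, lie in $B^{1+\gamma/2}_{2,\infty}(\mathbb R^d)$. This is proved for elliptic systems and planar Stokes systems in every bounded open set, and for Stokes systems in John domains of any dimension. For a single equation in an arbitrary bounded domain, the worst error is comparable, for every small $\varepsilon$, to the energy of harmonic measure at distances below $\varepsilon$. On an Ahlfors regular boundary the rate $O(\varepsilon)$ therefore forces harmonic measure to be rectifiable. In a simply connected plane domain the interior exponent is determined by the integral means spectrum of the Riemann map. We also prove the rate $O(\varepsilon^\tau)$ for Stokes systems in $C^{0,\tau}$ domains, cusps included, and show that the exponent is optimal for $d\ge3$.

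## 1. Introduction and main results

When the boundary is $C^{1,1}$, the $L^2$ error in periodic homogenization of the Dirichlet problem is $O(\varepsilon)$, both for elliptic systems [17] and for Stokes systems [9]. For symmetric coefficients in Lipschitz domains this rate holds up to a logarithm, by Kenig, Lin and Shen [13] for elliptic systems and by Xu [18] for Stokes systems. These proofs use nontangential maximal functions, and [18] also excludes external cusps. They do not show how much boundary regularity a given rate requires, nor what the rate is when the boundary is fractal, has cusps, or has pieces of small capacity. We address these questions here.

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded open set, let $F\in L^2(\Omega;\mathbb R^m)$, and put $\mathcal L_\varepsilon=-\operatorname{div}[A(x/\varepsilon)\nabla]$. We consider the Stokes system, for which $m=d$,

$$
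(\mathbf S)\qquad \mathcal L_\varepsilon u_\varepsilon+\nabla p_\varepsilon=F,\quad \operatorname{div}u_\varepsilon=0\ \text{ in }\Omega,\qquad u_\varepsilon=0\ \text{ on }\partial\Omega,
$$

and the elliptic system

$$
(\mathbf E)\qquad \mathcal L_\varepsilon u_\varepsilon=F\ \text{ in }\Omega,\qquad u_\varepsilon=0\ \text{ on }\partial\Omega .
$$

A *medium* is a real measurable tensor $A=(a_{ij}^{\alpha\beta})$ such that, for some $\mu\in(0,1]$,

$$
\mu|X|^2\le A(y)X\cdot X\le\mu^{-1}|X|^2\quad(X\in\mathbb R^{m\times d}),\qquad A=A^*,\qquad A\text{ is }\mathbb Z^d\text{-periodic}. \tag{1.1}
$$

Let $V$ be $H^1_0(\Omega;\mathbb R^m)$ in case (E), and its divergence-free subspace in case (S). Functions in $H_0^1(\Omega)$ are always extended by zero. The solution $u_\varepsilon\in V$ and the homogenized solution $u_0\in V$ are defined by

$$
a_\varepsilon(u_\varepsilon,\phi)=a_0(u_0,\phi)=\int F\cdot\phi\qquad\text{for all }\phi\in V.
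$$

Here $a_\varepsilon(u,\phi)=\int A(x/\varepsilon)\nabla u\cdot\nabla\phi$, and $a_0$ is the same form with the homogenized tensor $\widehat A$.

We say that $\Omega$ has *thick complement* if $|B(x,r)\setminus\Omega|\ge c_0r^d$ for some $c_0>0$, all $x\notin\Omega$ and all $0<r\le1$. The correctors $(\chi,\pi)$ and John domains are recalled in Section 2.

**Theorem 1.1 (Convergence rates).** *Let $A_0$ be a constant medium and $0<\gamma<1$. Let $\Omega$ be a bounded open set. In case* (S) *with $d\ge3$, assume that $\Omega$ is a John domain or has thick complement. The following are equivalent.*

*(a) For every medium $A$ with $\widehat A=A_0$ and Hölder continuous corrector $\chi$, there is $C$ such that*

$$
\|u_\varepsilon-u_0\|_{L^2(\Omega)}\le C\varepsilon^\gamma\|F\|_{L^2(\Omega)}\qquad\text{for all }F\text{ and all }\varepsilon>0. \tag{1.2}
$$

*(b) Estimate (1.2) holds for each member of the finite family $\mathcal A$ of smooth laminates constructed in Theorem 4.2. This family does not depend on $\Omega$ or $\gamma$.*

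*(c) There is $C$ such that the solutions of the problem with coefficients $A_0$ satisfy*

$$
\int_{\mathbb R^d}|\nabla u_0(x+h)-\nabla u_0(x)|^2dx\le C|h|^\gamma\|F\|_{L^2(\Omega)}^2\qquad\text{for all }F\text{ and all }h\in\mathbb R^d. \tag{1.3}
$$

*If $\Omega$ has thick complement, the condition on $\chi$ in (a) can be dropped.*

The corrector is automatically Hölder continuous if $m=1$, if $d=2$, or if $A\in\mathrm{VMO}$ (see [10, 18] for Stokes systems). So for a single equation, and for both systems in the plane, the theorem requires no regularity of the domain or the coefficients. Estimates for the gradient and the pressure are given in Theorem 3.3.

For a single equation we find the exact order of the error. Let $m=1$ and let $\Omega$ be connected. Fix $\mu\le1/2$ and a nonempty open set $D\subset\Omega$, possibly $D=\Omega$. Put

$$
\mathcal E_D(\varepsilon)=\sup\|u_\varepsilon-u_0\|_{L^2(D)},
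$$

where the supremum is over all $A$ satisfying (1.1) with $\widehat A=I$ and all $F$ in the unit ball of $L^2(D)$. Let $\omega^x$ be harmonic measure with pole $x$, let $\omega=\omega^{x_0}$ for a fixed $x_0\in\Omega$, and let $\omega_F=\int F(x)\,\omega^x\,dx$. For a positive measure $\nu$ set

$$
\mathcal C_\nu(r)=\int\nu(B(x,r))\,d\nu(x),\qquad I_\varepsilon(\nu)=\int_0^\varepsilon\mathcal C_\nu(r)\,\frac{dr}{r^{d-1}} .
$$

**Theorem 1.2 (Exact order of the error).** *For every bounded domain $\Omega$ and all sufficiently small $\varepsilon$,*

$$
\mathcal E_D(\varepsilon)\approx\sup\big\{I_\varepsilon(\omega_F):\ 0\le F\in L^2(D),\ \|F\|_{L^2(D)}\le1\big\}\ge c\varepsilon . \tag{1.4}
$$

*If $D\Subset\Omega$, then $\mathcal E_D(\varepsilon)\approx I_\varepsilon(\omega)$. The constants do not depend on $\varepsilon$.*

**Corollary 1.3.** *Let $D\Subset\Omega$.*

1. *For $\gamma>0$, $\mathcal E_D(\varepsilon)=O(\varepsilon^\gamma)$ if and only if $\mathcal C_\omega(r)=O(r^{d-2+\gamma})$.*
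2. *Let $\partial\Omega$ be Ahlfors $(d-1)$-regular. Then $\mathcal E_D(\varepsilon)=O(\varepsilon)$ if and only if $\omega$ has a density in $L^2(\partial\Omega,\mathcal H^{d-1})$. In that case $\omega$ is carried by a $(d-1)$-rectifiable set.*
3. *Let $\varphi$ map the unit disc conformally onto $\Omega\subset\mathbb R^2$, and put*
$$
\beta_\varphi(t)=\limsup_{r\to1}\frac{\ln\int_0^{2\pi}|\varphi'(re^{i\theta})|^t\,d\theta}{\ln(1/(1-r))}.
$$
*Then $\gamma_\Omega=\sup\{\gamma:\mathcal E_D(\varepsilon)=O(\varepsilon^\gamma)\}$ is the unique positive root of $\gamma+\beta_\varphi(-\gamma)=1$. It always exceeds $0.7$, and it is less than $1$ for some $\Omega$.*

Thus the interior exponent is the lower correlation dimension of harmonic measure minus $d-2$. In the disc slit along a radius, the density of $\omega$ behaves like $|x|^{-1/2}$ at the tip. Hence $\mathcal E_D(\varepsilon)\approx\varepsilon\ln(1/\varepsilon)$ there, and the logarithm cannot be removed.

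Our last theorem gives explicit rates for systems. It allows external cusps, where the Stokes pressure need not belong to $L^2$.

**Theorem 1.4 (Hölder and John domains).** *The following hold for both* (S) *and* (E). *Let $0<\tau<1$.*

1. *If $\Omega$ is a bounded $C^{0,\tau}$ domain, then (1.2) holds with $\gamma=\tau$ for every medium.*
2. *If $d\ge3$, there are a bounded $C^{0,\tau}$ domain and a smooth medium for which (1.2) fails for every $\gamma>\tau$.*
3. *If $d\ge2$, there are a John domain and a smooth medium for which (1.2) fails for every $\gamma>\tau$.*

In Lipschitz domains, deducing a rate from regularity of the homogenized problem is a familiar step; see [13, 18] and, for a general recent version, Senik [16]. To our knowledge, the converse and the treatment of general open sets are new.

There are two main ingredients. For the upper bound, the corrector must vanish on the complement of $\Omega$. A cut-off built from the distance function costs too much where the complement has small capacity. We build the cut-off from the positive and negative parts of $u_0$ itself. For the lower bound, we use laminates whose homogenized tensor is their harmonic mean. Their errors add up to a sum of squares, which can be estimated by the Fourier transform in $\mathbb R^d$.

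Several tools are borrowed. Smoothed two-scale expansions and the use of $\nabla\chi$ as a multiplier go back to Zhikov and Pastukhova [19]. Obtaining the $L^2$ rate as the square of the energy rate is the idea of Suslina's duality argument [17]. The lower bound is a quantitative form of the complementary energy principle behind the Voigt–Reuss bounds [12]. Section 6 uses Savaré's translation method [15] and the critical hole size of Cioranescu and Murat [4].

The lower bounds concern the worst medium with a given $\widehat A$; particular media, such as constant ones, converge faster. We do not characterize the endpoint $\gamma=1$ for systems. We also do not know whether the geometric assumption in Theorem 1.1 is needed.

Section 2 collects preliminary facts. Section 3 contains the energy estimates, and Section 4 the proof of Theorem 1.1. Section 5 treats a single equation. Theorem 1.4 is proved in Section 6.

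We use the following notation.

- $\|\cdot\|$ is the norm of $L^2(\mathbb R^d)$, and $\hat f$ is the unitary Fourier transform.
- $\delta(x)=\operatorname{dist}(x,\mathbb R^d\setminus\Omega)$ and $Y=[0,1)^d$.
- $B_n=B(n,d)$ for $n\in\mathbb Z^d$, and $\lambda B$ is the concentric dilate of a ball $B$.
- $e_1,\dots,e_d$ is the standard basis. The constants $c,C$ never depend on $\varepsilon$.

## 2. Preliminaries

### 2.1. The smoothing operator

Let $S_\varepsilon$ be the Fourier projection onto $\{|\xi|\le1/\varepsilon\}$. For $f\in H^1(\mathbb R^d)$ put

$$
[f]_\varepsilon^2=\varepsilon^2\|\nabla^2S_\varepsilon f\|^2+\|\nabla(f-S_\varepsilon f)\|^2=\int\min(1,\varepsilon|\xi|)^2|\xi|^2|\hat f|^2\,d\xi .
$$

Then $\|f-S_\varepsilon f\|\le\varepsilon[f]_\varepsilon$. Both the maximum and the mean of $|e^{ih\cdot\xi}-1|^2$ over $|h|\le\varepsilon$ are comparable to $\min(1,\varepsilon|\xi|)^2$. Therefore

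$$
[f]_\varepsilon\approx\sup_{|h|\le\varepsilon}\|\nabla f(\cdot+h)-\nabla f\|. \tag{2.1}
$$

**Lemma 2.1.** *Let $g,g'\in L^2(\mathbb R^d)$ have Fourier transforms supported in $\{|\xi|\le1\}$. Let $\rho$ be periodic and integrable on $Y$. Then*

$$
\sum_{n\in\mathbb Z^d}\|g\|^2_{C^1(4B_n)}\le C\|g\|^2,\qquad \int\rho\,gg'=\int_Y\rho\,\int gg'. \tag{2.2}
$$

*In particular $\|\rho g\|=\|\rho\|_{L^2(Y)}\|g\|$ if $\rho\in L^2(Y)$.*

*Proof.* The inequality follows from the Sobolev embedding on each ball, since $\|\nabla^jg\|\le\|g\|$ for all $j$. It shows that $\sum_n(gg')(\cdot+n)$ is bounded. The Fourier transform of $gg'$ vanishes on $2\pi\mathbb Z^d\setminus\{0\}$, so this periodic function equals the constant $\int gg'$. ∎

For $0<\gamma<1$ we also set

$$
T_\varepsilon(f)=\int_{\varepsilon|\xi|\le1}\varepsilon|\xi|^3|\hat f|^2d\xi,\qquad R_\varepsilon(f)=\int_{\varepsilon|\xi|>1}(\varepsilon|\xi|)^{\gamma/2}|\xi|^2|\hat f|^2d\xi .
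$$

**Lemma 2.2.** *Let $f$ be real-valued, with $\|f\|_{H^1}\le1$ and $[f]_t^2\le t^\gamma$ for all $t>0$. If $g$ is $f$, $f_+$ or $f_-$, then*

$$
[g]_\varepsilon^2+T_\varepsilon(g)+R_\varepsilon(g)\le C\varepsilon^\gamma .
$$

*Proof.* Let $s=1+\gamma/2<s_1<3/2$. The quantity $\|f\|_{H^1}+\sup_t t^{-\gamma/2}[f]_t$ is an equivalent norm on $B^s_{2,\infty}=(L^2,H^{s_1})_{s/s_1,\infty}$. By the theorem of Bourdaud and Meyer [3], $\||f|\|_{H^{s_1}}\le C\|f\|_{H^{s_1}}$ when $0<s_1<3/2$. Since $f\mapsto|f|$ is a contraction in $L^2$, the $K$-functional of $|f|$ is at most a constant times that of $f$. Thus $[g]_t^2\le Ct^\gamma$.

The shell $|\xi|\approx1/t$ therefore contributes at most $Ct^\gamma$ to $\int|\xi|^2|\hat g|^2$. Summing over dyadic shells gives

$$
T_\varepsilon(g)\le C\sum_{j\ge0}2^{-j}(2^j\varepsilon)^\gamma,\qquad R_\varepsilon(g)\le C\sum_{j\ge0}2^{j\gamma/2}(2^{-j}\varepsilon)^\gamma .\qquad∎
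$$

### 2.2. Correctors

For $X\in\mathbb R^{m\times d}$, let $(\chi X,\pi X)\in H^1_{per}\times L^2_{per}$ be the mean-zero solution of

$$
-\operatorname{div}A(X+\nabla\chi X)+\nabla\pi X=0,\qquad\operatorname{div}\chi X=0 .
$$

In case (E), the constraint and all terms containing $\pi$ are omitted, here and below. The homogenized tensor is $\widehat AX=\int_YA(X+\nabla\chi X)$. It satisfies (1.1), and

$$
\widehat AX\cdot X=\int_YA(X+\nabla\chi X)\cdot(X+\nabla\chi X). \tag{2.3}
$$

A periodic divergence-free field $b$ of mean zero can be written as $b_i=\partial_jE_{ij}$, with the skew potential $E_{ij}=\Delta^{-1}(\partial_jb_i-\partial_ib_j)$. Hence there is $E\in H^1_{per}$ such that

$$
\big[A(X+\nabla\chi X)-(\pi X)I-\widehat AX\big]_i^\alpha=\partial_jE_{ij}^\alpha X,\qquad E_{ij}^\alpha=-E_{ji}^\alpha . \tag{2.4}
$$

In case (S) we likewise write $\chi^\alpha=\partial_j\Psi_{\alpha j}$ with $\Psi$ skew. The $H^1(Y)$ norms of $\chi,E,\Psi$ and the $L^2(Y)$ norm of $\pi$ are bounded in terms of $d,m,\mu$. If $\chi$ is Hölder continuous, then $\Psi\in C^1$ by Schauder theory.

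**Lemma 2.3.** *If $\chi\in C^{0,\sigma}$ with $0<\sigma<1$, then $\||\nabla\chi|f\|_{L^2(B_n)}\le C\|f\|_{H^1(B_n)}$.*

*Proof.* Caccioppoli's inequality (see [8, 18] for Stokes systems) gives $\int_{B(y,r)}|\nabla\chi|^2\le Cr^{d-2+2\sigma}$ for $r\le1$. Hence $\int_{B_n}|\nabla\chi(x)|^2|x-y|^{2-d-\sigma}dx\le C$.

Put $G=|f|+|\nabla f|$. The bound $|f(x)|\le C\int_{B_n}G(y)|x-y|^{1-d}dy$ and Cauchy's inequality give

$$
|f(x)|^2\le C\int_{B_n}G(y)^2|x-y|^{2-d-\sigma}dy .
$$

Multiply by $|\nabla\chi(x)|^2$ and integrate. ∎

### 2.3. The divergence equation in John domains

A bounded domain is *$J$-John* with centre $x_0$ if every point is joined to $x_0$ by a curve $\Gamma$, parametrized by arc length, with $\delta(\Gamma(t))\ge t/J$. In such a domain every $f\in L^2$ of mean zero is the divergence of some $b\in H_0^1$ with

$$
\|\nabla b\|\le C(d,J)\|f\|; \tag{2.5}
$$

see [1, 5]. A local version of (2.5) is false in general, as a slit shows. It does hold where the complement has small capacity.

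**Lemma 2.4.** *There are $\kappa,R,C>0$, depending only on $d$ and $J$, with the following property. Let $\Omega$ be $J$-John with $\delta(x_0)\ge1$. Suppose that $\|1-\psi\|_{H^1(2B_n)}\le\kappa$ for some $\psi\in H_0^1(\Omega)$. Then every $f\in L^2(\Omega\cap B_n)$ of mean zero equals $\operatorname{div}b$, where $b\in H_0^1(\Omega;\mathbb R^d)$ vanishes outside $B(n,R)$ and $\|b\|_{H^1}\le C\|f\|$.*

*Proof.* We first cover $\Omega\cap2B_n$ by boundedly many John domains of unit size. Put $\rho=\min(\delta,1)$. Stop the John curve of each point of $\Omega\cap2B_n$ when it first reaches $\{\rho=1\}$, which happens within length $J$. Choose a maximal $\frac14$-separated set $y_1,\dots,y_L$ of the endpoints; then $L\le C(d,J)$. Prolong each curve to some $y_i$ by a segment of length at most $\frac14$. The resulting curves satisfy $\rho(\Gamma(t))\ge t/(2J+2)$.

Let $\Omega_i$ be the union of the balls $B(y,\rho(y))$ over all points $y$ of the curves ending at $y_i$. These sets cover $\Omega\cap2B_n$, and

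$$
B(y_i,1)\subset\Omega_i\subset\Omega\cap B(n,R),\qquad R=2d+J+3.
$$

Each $\Omega_i$ is $(4J+5)$-John with centre $y_i$. Indeed, from a point of $B(y,\rho(y))$ go straight to $y$ and then follow $\Gamma$. On the segment, the distance to $\partial\Omega_i$ is at least the length travelled. At $\Gamma(t)$, the length travelled is at most $\rho(y)+t\le\rho(\Gamma(t))+2t\le(4J+5)\rho(\Gamma(t))$.

Next consider the balls $B^j=(1+\frac j{L+1})B_n$, $0\le j\le L+1$. By the pigeonhole principle there is $j\le L$ such that $B^j$ and $B^{j+1}$ meet the same domains $\Omega_i$. We keep only these domains. Following a John curve a short way from a point of $\Omega_i\cap B^j$, we find a ball of radius $c(d,J)$ inside $\Omega_i\cap B^{j+1}$. Let $\zeta_i$ be translates of one smooth function of integral $1$, supported in these balls.

Now let $f\in L^2(\Omega\cap B^{j+1})$ have mean zero. Write $f=\sum f_i$, where the $f_i$ are restrictions of $f$ to disjoint subsets of the $\Omega_i$, and put $c_i=\int f_i$. By (2.5), $f_i-c_i\zeta_i=\operatorname{div}b_i$ with $b_i\in H^1_0(\Omega_i)$.

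Since $\sum c_i=0$, we have $\sum c_i\zeta_i=\operatorname{div}W$ with $W\in C_c^\infty(B^{j+1})$ and $\|W\|_{C^1}\le C\|f\|$. Such a $W$ is obtained by integrating translates of the bump along the segments between the centres. The field $b=\sum b_i+\psi W$ belongs to $H_0^1(\Omega)$, has norm at most $C\|f\|$, and satisfies

$$
f-\operatorname{div}b=\operatorname{div}((1-\psi)W).
$$

This remainder has mean zero, vanishes a.e. outside $\Omega\cap B^{j+1}$, and has norm at most $C\kappa\|f\|$. Choose $\kappa$ with $C\kappa\le\frac12$ and iterate. ∎

## 3. $O(\varepsilon^{\gamma/2})$ convergence rate for the gradient and the pressure

For $v\in V$ put

$$
w=S_\varepsilon v,\qquad\bar v=w+\varepsilon\chi(\cdot/\varepsilon)\nabla w .
$$

In general $\bar v\notin V$. The next lemma corrects this. It is the only step of the upper bound that involves the geometry of $\Omega$.

A *positive splitting* of $v$ is a list $\mathcal F$ of $2m$ nonnegative functions $f_1^\alpha,f_2^\alpha\in H_0^1(\Omega)$ with $v^\alpha=f_1^\alpha-f_2^\alpha$.

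**Lemma 3.1 (Admissible two-scale expansion).** *Assume one of the following.*

- *(i) $|\{v=0\}\cap B(x,\varepsilon)|\ge c_0\varepsilon^d$ for all $x\notin\Omega$. Put $N=[v]_\varepsilon$.*
- *(ii) $\chi$ is Hölder continuous and, in case* (S), *$\Omega$ is $J$-John with $\varepsilon\le\delta(x_0)$. Put $N=\sum_{f\in\mathcal F}[f]_\varepsilon$ for a positive splitting $\mathcal F$.*
- *(iii) $d=2$. Put $N=\sum_{f\in\mathcal F}\big([f]_\varepsilon+R_\varepsilon(f)^{1/2}\big)$ for a positive splitting $\mathcal F$.*

*Then $[v]_\varepsilon\le N$, and there is $\tilde v\in V$ such that*

$$
\|\nabla(\tilde v-\bar v)\|+\varepsilon^{-1}\|\tilde v-\bar v\|\le CN. \tag{3.1}
$$

*Besides $d,m,\mu$, the constant depends only on $c_0$ in (i), on the Hölder exponent and norm of $\chi$ (and on $J$ for* (S)*) in (ii), and on $\gamma$ in (iii).*

*Proof.* The bound $[v]_\varepsilon\le N$ is the triangle inequality. By scaling we may take $\varepsilon=1$. In case (i), let $\mathcal F$ be the list of components of $v$. Set

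$$
g_n=\max_{f\in\mathcal F}|\nabla S_1f(n)|,\qquad \theta_n=\sum_{f\in\mathcal F}\Big(\|\nabla^2S_1f\|_{C^1(4B_n)}+\|f-S_1f\|_{H^1(4B_n)}\Big).
$$

In case (iii), add $\sum_f\|f-S_1f\|_{L^\infty(4B_n)}$ to $\theta_n$. Lemma 2.1, together with the local embedding of $H^{1+\gamma/4}(\mathbb R^2)$ in $L^\infty$ in case (iii), gives

$$
\sum_n\theta_n^2\le CN^2. \tag{3.2}
$$

Let $\eta_n=\eta(\cdot-n)\in C_c^\infty(B_n)$ be a partition of unity. Define

$$
z_n=\eta_n\chi\nabla w\quad\text{for (E)},\qquad z_n^\alpha=\partial_j(\eta_n\Psi_{\alpha j}\nabla w)=\eta_n\chi^\alpha\nabla w+\Psi_{\alpha j}\partial_j(\eta_n\nabla w)\quad\text{for (S)}.
$$

For (S), skewness gives $\operatorname{div}z_n=0$. In both cases

$$
\|z_n\|_{H^1}\le C(g_n+\theta_n),\qquad\Big\|\sum_nz_n-\chi\nabla w\Big\|_{H^1}\le C\|\nabla^2w\|\le CN,
$$

where the second bound uses Lemma 2.1. It suffices to find $\tilde z_n\in V$, vanishing outside a ball of fixed radius about $n$, such that

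$$
\|\tilde z_n-z_n\|_{H^1}\le C\theta_n. \tag{3.3}
$$

Indeed, only finitely many $\tilde z_n$ are then nonzero, and $\tilde v=v+\sum\tilde z_n$ satisfies (3.1) by (3.2) and bounded overlap.

Fix a large constant $\Lambda$. If $g_n\le\Lambda\theta_n$, take $\tilde z_n=0$. From now on suppose that $g_n>\Lambda\theta_n$. Let $f\in\mathcal F$ attain the maximum defining $g_n$, and put $f_0=S_1f$. Then $|\nabla f_0-\nabla f_0(n)|\le C\theta_n$ on $4B_n$.

*Case (i).* Suppose $B_n\not\subset\Omega$. Then $\nabla f=0$ on a subset of $4B_n$ of measure at least $c_0$, and on this subset $|\nabla(f-f_0)|\ge g_n-C\theta_n$. Hence $c_0^{1/2}(g_n-C\theta_n)\le\theta_n$, which is impossible for large $\Lambda$. So $B_n\subset\Omega$, and we take $\tilde z_n=z_n$.

*Cases (ii) and (iii).* Now $f\ge0$. Let $\nu=\nabla f_0(n)/g_n$. For $x\in2B_n$, the mean of $f$ over $B(x-\nu,1)\subset4B_n$ equals $f_0(x)-g_n+O(\theta_n)$. This mean is nonnegative. Therefore, for large $\Lambda$,

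$$
f_0\ge\tfrac34g_n\quad\text{on }2B_n. \tag{3.4}
$$

Define the cut-off

$$
\psi=\min(1,2f/g_n)\in H_0^1(\Omega).
$$

In case (iii), $f\ge\frac34g_n-\theta_n\ge\frac12g_n$ on $2B_n$, so $\psi=1$ there. Every $\phi\in C_c^\infty(B_n)$ then equals $\psi\phi\in H_0^1(\Omega)$. By density $z_n\in V$, and we take $\tilde z_n=z_n$.

In case (ii), let $Z=\{\psi<1\}\cap2B_n$. By (3.4), $|f-f_0|\ge g_n/4$ on $Z$, so $|Z|\le16\theta_n^2/g_n^2$. On $2B_n$ we have

$$
|1-\psi|\le\mathbf 1_Z,\qquad|\nabla\psi|\le C\mathbf 1_Z+2|\nabla(f-f_0)|/g_n .
$$

Consequently

$$
\|1-\psi\|_{H^1(2B_n)}\le C\theta_n/g_n\le C/\Lambda. \tag{3.5}
$$

Since $|z_n|\le Cg_n$ and $|\nabla z_n|\le Cg_n(1+|\nabla\chi|)$, Lemma 2.3 and (3.5) yield $\|(1-\psi)z_n\|_{H^1}\le C\theta_n$. Both $\psi$ and $z_n$ are bounded, so $\psi z_n\in H_0^1(\Omega)$. For (E), take $\tilde z_n=\psi z_n$.

For (S), the function $\operatorname{div}(\psi z_n)=\operatorname{div}((\psi-1)z_n)$ belongs to $L^2(\Omega\cap B_n)$, has mean zero, and has norm at most $C\theta_n$. If $\Lambda$ is large, (3.5) allows us to apply Lemma 2.4 to it. With the resulting field $b$, the choice $\tilde z_n=\psi z_n-b$ satisfies (3.3). ∎

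**Lemma 3.2.** *For every $\phi\in H^1(\mathbb R^d;\mathbb R^m)$,*

$$
\Big|a_\varepsilon(\bar v,\phi)-a_0(w,\phi)-\int\big(\pi(\cdot/\varepsilon)\nabla w\big)\operatorname{div}\phi\Big|\le C[v]_\varepsilon\|\nabla\phi\|. \tag{3.6}
$$

*Under the assumptions of Lemma 3.1,*

$$
\|\nabla(u_\varepsilon-\tilde v)\|\le C\big\{N+\|\nabla(v-u_0)\|\big\}. \tag{3.7}
$$

*Proof.* Take $\varepsilon=1$. We have

$$
\nabla\bar v=\nabla w+(\nabla\chi)\nabla w+H,\qquad H_i^\alpha=\chi^\alpha\partial_i\nabla w. \tag{3.8}
$$

The field $\partial_j(E_{ij}^\alpha\nabla w)$ is divergence free and square integrable, hence orthogonal to gradients. By (2.4), the expression inside the absolute value in (3.6) therefore equals

$$
\int\big[(AH)_i^\alpha-E_{ij}^\alpha\partial_j\nabla w\big]\partial_i\phi^\alpha .
$$

Lemma 2.1 bounds this by $C\|\nabla^2w\|\|\nabla\phi\|$, which proves (3.6).

For $\phi\in V$, (3.6) and (3.1) give $|a_\varepsilon(\tilde v,\phi)-a_0(v,\phi)|\le CN\|\nabla\phi\|$. Subtract the identity $a_\varepsilon(u_\varepsilon,\phi)=a_0(u_0,\phi)$ and take $\phi=u_\varepsilon-\tilde v$. ∎

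**Theorem 3.3.** *Let $\Omega$ be as in Theorem 1.1 and assume (1.3). Let $\widehat A=A_0$, and suppose that $\chi$ is Hölder continuous or that $\Omega$ has thick complement. Then, for small $\varepsilon$, Lemma 3.1 applies to $v=u_0$ with*

$$
N^2+T_\varepsilon(u_0)\le C\varepsilon^\gamma\|F\|^2, \tag{3.9}
$$

*and*

$$
\big\|\nabla\big(u_\varepsilon-u_0-\varepsilon\chi(\cdot/\varepsilon)\nabla S_\varepsilon u_0\big)\big\|\le C\varepsilon^{\gamma/2}\|F\|. \tag{3.10}
$$

*For* (S) *in a John domain we also have*

$$
\|p_\varepsilon-p_0-\pi(\cdot/\varepsilon)\nabla S_\varepsilon u_0\|_{L^2(\Omega)/\mathbb R}\le C\varepsilon^{\gamma/2}\|F\|. \tag{3.11}
$$

*Proof.* If the complement is thick, use (i). Otherwise use (ii) or (iii), with the positive and negative parts of the components of $u_0$. Then (3.9) follows from (2.1) and Lemma 2.2, and (3.10) follows from (3.1) and (3.7).

For $\phi\in H_0^1(\Omega;\mathbb R^d)$ we have $\int(p_\varepsilon-p_0)\operatorname{div}\phi=a_\varepsilon(u_\varepsilon,\phi)-a_0(u_0,\phi)$. By (3.6) and (3.10), this differs from $\int(\pi(\cdot/\varepsilon)\nabla w)\operatorname{div}\phi$ by at most $C\varepsilon^{\gamma/2}\|F\|\|\nabla\phi\|$. Now (2.5) gives (3.11). ∎

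## 4. $O(\varepsilon^\gamma)$ convergence rate in $L^2(\Omega)$ and its converse

**Lemma 4.1 (Upper bound).** *Under the assumptions of Lemma 3.1,*

$$
\Big|\int F\cdot(u_\varepsilon-u_0)\Big|\le C\Big\{N^2+T_\varepsilon(v)+\|\nabla(v-u_0)\|^2+\varepsilon\|F\|\big(\|\nabla v\|+N\big)\Big\}. \tag{4.1}
$$

*If $m=1$, the term $T_\varepsilon(v)$ can be omitted.*

*Proof.* Take $\varepsilon=1$ and put $r=\tilde v-\bar v$. Let $\mathcal T$ stand for any linear combination, with bounded constant coefficients, of the integrals $\int\partial_iw^\alpha\,\partial_j\partial_kw^\beta$. By Plancherel's theorem $|\mathcal T|\le CT_1(v)$. If $m=1$, then $\mathcal T=0$, because $\xi_i\xi_j\xi_k|\hat w|^2$ is odd.

By (3.8), (2.2) and (2.3),

$$
a_1(\bar v,\bar v)=a_0(w,w)+\mathcal T+O(N^2)=a_0(v,v)+\mathcal T+O(N^2).
$$

By (3.6) and (3.1),

$$
a_1(\bar v,r)=a_0(w,r)+\int(\pi\nabla w)\operatorname{div}r+O(N^2).
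$$

Integration by parts gives $|a_0(w,r)|\le C\|\nabla^2w\|\|r\|\le CN^2$. In case (S), $\operatorname{div}r=-\operatorname{div}\bar v=-\chi^\alpha\partial_\alpha\nabla w$, so the pressure term is of the form $\mathcal T$ by (2.2). Also $a_1(r,r)\le CN^2$. Altogether,

$$
a_1(\tilde v,\tilde v)=a_0(v,v)+\mathcal T+O(N^2). \tag{4.2}
$$

The weak formulations and symmetry give

$$
\begin{aligned}
\int F\cdot u_\varepsilon&=2\int F\cdot\tilde v-a_1(\tilde v,\tilde v)+a_1(u_\varepsilon-\tilde v,u_\varepsilon-\tilde v),\\
\int F\cdot u_0&=2\int F\cdot v-a_0(v,v)+a_0(u_0-v,u_0-v).
\end{aligned}
$$

Subtract, and use (4.2), (3.7) and $\|\tilde v-v\|\le C(\|\nabla v\|+N)$. ∎

**Theorem 4.2 (Lower bound).** *Let $A_0$ be constant and satisfy (1.1). For each of* (S) *and* (E) *there are $c>0$ and a finite family $\mathcal A$ of smooth media, with ellipticity constant $\mu/2$ and homogenized tensor $A_0$, such that*

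$$
\sum_{A\in\mathcal A}\int F\cdot(u_0-u_\varepsilon^A)\ge c\,[u_0]_\varepsilon^2 \tag{4.3}
$$

*for every bounded open set $\Omega$, every $F\in L^2(\Omega;\mathbb R^m)$ and every $\varepsilon>0$.*

*Proof.* Let $k\in2\pi\mathbb Z^d\setminus\{0\}$ and let $a\in\mathbb R^m$ be a unit vector, with $a\perp k$ in case (S). Put $M=a\otimes k/|k|$. For $\vartheta\in\{\pm\cos,\pm\sin\}$ define $A$ through its inverse:

$$
A(y)^{-1}X=A_0^{-1}X+\tfrac\mu2\,\vartheta(k\cdot y)\,(M\cdot X)\,M .
$$

This is a smooth medium with ellipticity constant $\mu/2$. The field $\vartheta(k\cdot y)M$ is the gradient of a periodic vector field, which is divergence free in case (S). So for constant $X$ the field $A^{-1}A_0X$ has the form $X+\nabla\chi X$, and its flux $A_0X$ is constant. It therefore solves the cell problem, and $\widehat A=A_0$.

Put $g=M\cdot A_0\nabla u_0$ and $\vartheta_\varepsilon=\vartheta(k\cdot x/\varepsilon)$, and let

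$$
G=A(x/\varepsilon)^{-1}A_0\nabla u_0=\nabla u_0+\tfrac\mu2\vartheta_\varepsilon gM .
$$

Since $u_\varepsilon\in V$, we have $a_0(u_0,u_\varepsilon)=a_\varepsilon(u_\varepsilon,u_\varepsilon)=\int F\cdot u_\varepsilon$. Expanding the square gives

$$
\int_{\mathbb R^d}A(x/\varepsilon)(G-\nabla u_\varepsilon)\cdot(G-\nabla u_\varepsilon)=\int F\cdot(u_0-u_\varepsilon)+\frac\mu2\int\vartheta_\varepsilon g^2. \tag{4.4}
$$

Let $\Pi$ be the orthogonal projection of $L^2(\mathbb R^d;\mathbb C^{m\times d})$ onto the orthogonal complement of the gradients. The left side of (4.4) is at least $c\|\Pi(\vartheta_\varepsilon gM)\|^2$. When we sum over the four choices of $\vartheta$, the last term of (4.4) cancels. Hence

$$
\begin{aligned}
\sum_\vartheta\int F\cdot(u_0-u_\varepsilon)&\ge c\|\Pi(e^{ik\cdot x/\varepsilon}gM)\|^2=c\int\frac{|k\wedge\varepsilon\xi|^2}{|k|^2|k+\varepsilon\xi|^2}|\hat g(\xi)|^2d\xi\\
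&\ge c_k\int\min(1,\varepsilon|\xi|)^2\,\frac{|k\wedge\xi|^2}{|\xi|^2}\,|M\cdot A_0(\hat u_0\otimes\xi)|^2d\xi .
\end{aligned}\tag{4.5}
$$

Consider the compact set of pairs of real unit vectors $(\zeta,\xi)\in\mathbb R^m\times\mathbb R^d$, with $\zeta\perp\xi$ in case (S). Given such a pair, choose $k/|k|$ close to $\xi$ but not parallel to it, and choose an admissible $a$ close to $\zeta$. By ellipticity, $|k\wedge\xi|\,|M\cdot A_0(\zeta\otimes\xi)|>0$. By compactness there are finitely many pairs $(a,k)$ such that

$$
\sum_{(a,k)}|k\wedge\xi|^2|M\cdot A_0(\zeta\otimes\xi)|^2\ge c
$$

on the whole set. Let $\mathcal A$ be the list of the corresponding media. By homogeneity, the last inequality applies to the real and imaginary parts of $\hat u_0(\xi)$, which are orthogonal to $\xi$ in case (S). Summing (4.5) over the pairs gives (4.3). ∎

**Proof of Theorem 1.1.** The media in $\mathcal A$ have smooth correctors, so (a) implies (b). By (4.3) and (2.1), (b) implies (c).

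Assume (c), and let $A$ be as in Theorem 3.3. Lemma 4.1 with $v=u_0$, together with (3.9), gives $|\int F\cdot(u_\varepsilon-u_0)|\le C\varepsilon^\gamma\|F\|^2$ for small $\varepsilon$. The operator $F\mapsto u_\varepsilon-u_0$ is self-adjoint on $L^2(\Omega;\mathbb R^m)$, so (1.2) follows. For $\varepsilon$ bounded below, (1.2) follows from the energy estimate. ∎

## 5. Exact convergence rates for $m=1$

In this section $m=1$, $\widehat A=I$, and $\Omega$ is a bounded domain.

**Lemma 5.1.** *If $0\le F\in L^2(\Omega)$, then*

$$
[u_0]_\varepsilon^2+\varepsilon^2\|F\|^2\approx I_\varepsilon(\omega_F)+\varepsilon^2\|F\|^2, \tag{5.1}
$$

*with constants depending only on $d$.*

*Proof.* Let $\phi\in C_c^\infty(\mathbb R^d)$. The function $H(x)=\int\phi\,d\omega^x$ is harmonic in $\Omega$, and $\phi-H\in H_0^1(\Omega)$. Thus $\int\nabla u_0\cdot\nabla\phi=\int_\Omega F(\phi-H)$, that is,

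$$
-\Delta u_0=F-\omega_F\quad\text{in }\mathbb R^d. \tag{5.2}
$$

It follows that $[u_0]_\varepsilon^2=\int\min(|\xi|^{-2},\varepsilon^2)|\hat F-\hat\omega_F|^2d\xi$. The weight is comparable to $\int_0^\varepsilon e^{-r^2|\xi|^2}r\,dr$. So, for a finite positive measure $\nu$,

$$
\int\min(|\xi|^{-2},\varepsilon^2)|\hat\nu|^2d\xi\approx\int_0^\varepsilon\iint e^{-|x-y|^2/4r^2}d\nu(x)\,d\nu(y)\,\frac{dr}{r^{d-1}}. \tag{5.3}
$$

Use a grid of cubes $Q$ of diameter $r/2$ and the inequality $2\nu(Q)\nu(Q')\le\nu(Q)^2+\nu(Q')^2$. This gives

$$
\mathcal C_\nu(\lambda r)\le C\lambda^d\sum_Q\nu(Q)^2\le C\lambda^d\mathcal C_\nu(r)\qquad(\lambda\ge1). \tag{5.4}
$$

Hence the inner double integral in (5.3) is comparable to $\mathcal C_\nu(r)$, and (5.1) follows. ∎

If $0\le F\in L^2$ is supported in a fixed compact subset of $\Omega$, Harnack's inequality gives

$$
c\|F\|_{L^1}\,\omega\le\omega_F\le C\|F\|_{L^1}\,\omega. \tag{5.5}
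$$

The next lemma rests on a finite-difference form of Rellich's identity.

**Lemma 5.2.** *For small $\varepsilon$ we have $I_\varepsilon(\omega)\ge c\varepsilon$.*

*Proof.* For $F=e^{x_1}$ we have $\int F\partial_1u_0=-\int Fu_0\ne0$. By continuity in $L^2(\Omega)$, we may fix $0\le F\in C_c^\infty(\Omega)$ with $q:=\int F\partial_1u_0\ne0$. Put $u^t=u_0(\cdot+te_1)$ and

$$
\lambda(t)=\int Fu^t-\int\nabla u_0\cdot\nabla u^t .
$$

By (5.2), $\lambda(t)=\langle\omega_F,u^t\rangle\ge0$. The first integral is smooth in $t$, and the second is even in $t$. Therefore

$$
\lambda(t)-\lambda(-t)=2qt+O(t^2),\qquad\lambda(t)+\lambda(-t)=\|\nabla(u^t-u_0)\|^2+O(t^2).
$$

Since $\lambda\ge0$, the sum dominates the absolute value of the difference. By (2.1), $[u_0]_\varepsilon^2\ge c\varepsilon$ for small $\varepsilon$. Now use (5.1) and (5.5). ∎

**Proof of Theorem 1.2.** Let $M(\varepsilon)$ be the supremum of $[u_0]_\varepsilon^2$ over nonnegative $F$ in the unit ball of $L^2(D)$. Theorem 4.2 with $A_0=I$ gives $\mathcal E_D(\varepsilon)\ge cM(\varepsilon)$.

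For the opposite bound, let $F$ be in the unit ball of $L^2(D)$. The homogenized solutions with data $F_+$ and $F_-$ form a positive splitting of $u_0$. By the De Giorgi–Nash theorem, Lemma 3.1(ii) applies uniformly in $A$, with $N^2\le4M(\varepsilon)$. Lemma 4.1 and self-adjointness on $L^2(D)$ give $\mathcal E_D(\varepsilon)\le C(M(\varepsilon)+\varepsilon)$.

By (5.5) and Lemma 5.2, the supremum in (1.4) is at least $c\varepsilon$. By (5.1) it is then comparable to $M(\varepsilon)$ for small $\varepsilon$. This proves (1.4). The last assertion follows from (5.5). ∎

**Proof of Corollary 1.3.** Part 1 follows from Theorem 1.2 and the inequality $I_{2r}(\omega)\ge cr^{2-d}\mathcal C_\omega(r)$.

For part 2, let $\sigma$ be the restriction of $\mathcal H^{d-1}$ to $\partial\Omega$. If $\omega=k\sigma$ with $k\in L^2(\sigma)$, Cauchy's inequality gives $\mathcal C_\omega(r)\le Cr^{d-1}\|k\|^2_{L^2(\sigma)}$. Conversely, suppose that $\mathcal C_\omega(r)=O(r^{d-1})$, and put

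$$
k_r(x)=\int_{B(x,r)}\frac{d\omega(y)}{\sigma(B(y,r))}.
$$

Then $k_r\sigma\to\omega$ weakly, and $\|k_r\|^2_{L^2(\sigma)}\le Cr^{1-d}\mathcal C_\omega(2r)\le C$. So $\omega$ has a density in $L^2(\sigma)$. By [2], harmonic measure is rectifiable on any set of finite $\mathcal H^{d-1}$ measure on which it is absolutely continuous with respect to $\mathcal H^{d-1}$.

For part 3, take $x_0=\varphi(0)$. Let $G$ be the Green function with pole $x_0$, extended by zero, and put $L(r)=r^{-2}\int_{\{\delta<r\}}G^2$. For small $r$ and $x$ near $\partial\Omega$,

$$
\omega(B(x,r))\le Cr^{-2}\int_{B(x,2r)}G,\qquad G(x)\le C\,\omega\big(B(x,4\delta(x))\big).
$$

The first inequality follows by testing the equation $\Delta G=\omega$, valid away from the pole, with a cut-off function. For the second, consider the circle $|y-x|=\delta(x)/2$. There the Green function with pole $x$ is at most $C$ by Koebe's theorem, and $\omega^y(B(x,4\delta(x)))\ge c$ by Beurling's estimate [7]. The maximum principle carries the comparison to $y=x_0$.

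By (5.4), $\mathcal C_\omega(r)\approx r^{-2}\int\omega(B(x,r))^2dx$. The two inequalities therefore give $cL(r)\le\mathcal C_\omega(r)\le CL(3r)$. By part 1, $\gamma_\Omega$ is the supremum of those $\gamma$ for which $\int_\Omega G^2\delta^{-2-\gamma}<\infty$.

Near the unit circle, $G(\varphi(z))\approx1-|z|$ and $\delta(\varphi(z))\approx(1-|z|)|\varphi'(z)|$. So this integral is finite exactly when

$$
\int_0^1(1-r)^{-\gamma}\int_0^{2\pi}|\varphi'(re^{i\theta})|^{-\gamma}\,d\theta\,dr<\infty .
$$

This holds if $\gamma+\beta_\varphi(-\gamma)<1$. Conversely it implies $\gamma+\beta_\varphi(-\gamma)\le1$, because the inner integral increases with $r$.

The function $\beta_\varphi$ is finite, convex and nonnegative, and $\beta_\varphi(0)=0$. Hence $\gamma_\Omega$ is the stated root, $\gamma_\Omega\ge1/(1+\beta_\varphi(-1))$, and $\gamma_\Omega<1$ whenever $\beta_\varphi(-1)>0$. Hedenmalm and Shimorin [11] proved that $\beta_\varphi(-1)\le0.403$ for every univalent $\varphi$, so $\gamma_\Omega>0.7$. Bounded univalent maps with $\beta_\varphi(-1)>0$ are given by the lacunary series examples of Makarov and Rohde; see [14, Chapter 8]. ∎

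The role of $L(r)$ here parallels the role of boundary decay in Davies's estimates for domain perturbation [6].

## 6. Hölder and John domains

### 6.1. $O(\varepsilon^\tau)$ convergence rate in $C^{0,\tau}$ domains

**Proof of Theorem 1.4, part 1.** Near each boundary point, $\Omega$ is the region above a $C^{0,\tau}$ graph. So there are $c_1>0$, finitely many cut-off functions $0\le\eta_j\le1$, and unit vectors $\nu_j$ with two properties:

- $\delta(x+s\nu_j)\ge cs^{1/\tau}$ for $x\in\Omega\cap\operatorname{supp}\eta_j$ and small $s>0$;
- if $x\in\Omega$ and $\delta(x)<c_1$, then some $\eta_j$ equals $1$ on $B(x,c_1)$.

For small $t$, the map $\Phi_j(x)=x+t\eta_j(x)\nu_j$ is a diffeomorphism of $\mathbb R^d$. It sends $\Omega$ into itself and has a $2$-Lipschitz inverse, so $\delta(\Phi_j(x))\ge\delta(x)/2$. The composition $\Phi$ of all the $\Phi_j$ therefore satisfies

$$
\|\Phi-\mathrm{id}\|_{C^2}\le Ct,\qquad\delta(\Phi(x))\ge ct^{1/\tau}\quad(x\in\Omega).
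$$

For small $\varepsilon$, choose $t\approx\varepsilon^\tau$ so that the last lower bound equals $2\varepsilon$. Let $\|F\|=1$, and define

$$
v=u_0\circ\Phi^{-1}\quad\text{for (E)},\qquad v=\Big(\frac{(\nabla\Phi)\,u_0}{\det\nabla\Phi}\Big)\circ\Phi^{-1}\quad\text{for (S)}.
$$

The second formula is the Piola transform, which preserves divergence-free fields. The field $v$ vanishes where $\delta<2\varepsilon$, so $v_h=v(\cdot+h)\in V$ for $|h|\le\varepsilon$. A change of variables gives

$$
|a_0(v_h,v_h)-a_0(u_0,u_0)|+\|v_h-u_0\|\le Ct .
$$

It follows that

$$
a_0(v_h-u_0,v_h-u_0)=a_0(v_h,v_h)-a_0(u_0,u_0)-2\int F\cdot(v_h-u_0)\le C\varepsilon^\tau .
$$

By (2.1), $\|\nabla(v-u_0)\|^2+[v]_\varepsilon^2\le C\varepsilon^\tau$. In particular $[u_0]_\varepsilon^2\le C\varepsilon^\tau$ for small $\varepsilon$, and hence for all $\varepsilon$. Lemma 2.2 now gives

$$
T_\varepsilon(v)\le2T_\varepsilon(u_0)+2\|\nabla(v-u_0)\|^2\le C\varepsilon^\tau .
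$$

The field $v$ satisfies assumption (i) of Lemma 3.1. Lemma 4.1 and self-adjointness complete the proof. ∎

**Remark 6.1.** For $\tau=1$ the same proof gives $T_\varepsilon(v)\le C\varepsilon\ln(1/\varepsilon)$. It thus recovers the $L^2$ rate of [18], for zero divergence and zero boundary data, without nontangential maximal functions.

### 6.2. Domains with slow convergence

**Lemma 6.2.** *Let $\phi\in H^1(\mathbb R^d;\mathbb R^m)\cap H^2(\Omega;\mathbb R^m)$ and $F=-\operatorname{div}(A_0\nabla\phi)$ in $\Omega$. If $y\in H^1(\mathbb R^d;\mathbb R^m)$ and $\phi-y\in V$, then for every $r>0$*

$$
\|\nabla(\phi-u_0)\|^2\le C[\phi-u_0]_r\big(\|\nabla y\|+r^{-1}\|y\|\big). \tag{6.1}
$$

*Proof.* The field $\phi-u_0$ is $a_0$-orthogonal to $V$, and $\phi-u_0-y\in V$. Hence $a_0(\phi-u_0,\phi-u_0)=a_0(\phi-u_0,y)$. Apply Plancherel's theorem and Cauchy's inequality with the weight $\min(1,r|\xi|)$. ∎

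**Proof of Theorem 1.4, parts 2 and 3.** Fix any $A_0$. It suffices to find nonzero data $F_k$ and scales $r_k\to0$ such that

$$
[u_0]_{r_k}^2\ge c\,r_k^\tau|\ln r_k|^{-3}\|F_k\|^2. \tag{6.2}
$$

Indeed, since $\mathcal A$ is finite, (4.3) then gives one medium in $\mathcal A$ whose error in operator norm is at least $c\,r_k^\tau|\ln r_k|^{-3}$ at $\varepsilon=r_k$, for infinitely many $k$.

We give the constructions for (S). For (E), replace $\phi$ and $y$ by their first components times a fixed unit vector. We use the following fact in dimensions at least two. If $\eta$ is a cut-off function, then

$$
W_\eta=\partial_2(x_2\eta)\,e_1-\partial_1(x_2\eta)\,e_2
$$

is divergence free and equals $e_1$ on any open set where $\eta=1$.

*Part 2.* Choose disjoint balls $U_k$ centred on the face $\{x_d=0\}$ of the cube $(0,1)^d$, all contained in the ball of radius $\frac14$ about the centre of that face. Let $\eta_k\in C_c^\infty(U_k)$ equal $1$ on $\frac12U_k$. Put

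$$
\phi_k=\partial_d(\tfrac12x_d^2\eta_k)\,e_1-\partial_1(\tfrac12x_d^2\eta_k)\,e_d\quad(x_d>0),\qquad\phi_k=0\quad(x_d\le0).
$$

This field is Lipschitz and divergence free. It equals $x_de_1$ in the upper half of $\frac12U_k$, and $[\phi_k]_r^2\le C_kr$. Constants with subscript $k$ may depend on $U_k$ and $\eta_k$, but not on the scales chosen below.

For a small $r=r_k$ put $h=r^\tau$ and $\ell=(h^2r^{d-3})^{1/(d-1)}$, so that $r\ll\ell\le h$. Tile $\{x_d=0\}$ by cubes of side $\ell$. Let $Q_j$, with centres $x_j'$, be the cubes contained in $\frac14U_k$. Remove from $(0,1)^d$ the needles

$$
\{0\le x_d\le h-|x'-x_j'|^\tau\}.
$$

Do this for every $k$, and call the result $\Omega$. A bounded supremum of functions with $\tau$-Hölder constant at most $1$ has the same property, so $\Omega$ is a $C^{0,\tau}$ domain.

Fix $k$ and apply Lemma 6.2 to $\phi=\phi_k$; call the corresponding datum $F_k$. Let $W$ be a field of the form $W_\eta$ on $\mathbb R^{d-1}$, equal to $e_1$ for $|x'|\le1$ and supported in $|x'|<2$. This is where we use $d\ge3$. Let $\zeta$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put

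$$
y=(x_d)_+\,\zeta(x_d/h)\sum_jW\big((x'-x_j')/r\big).
$$

Then $\phi-y$ is Lipschitz, divergence free and zero outside $\Omega$, so it belongs to $V$. Moreover

$$
\|\nabla y\|^2+r^{-2}\|y\|^2\le C\ell^{1-d}r^{d-3}h^3=Ch. \tag{6.3}
$$

At each height $0<x_d<h/2$, the field $u_0$ vanishes on a ball of radius $cr$ at the centre of $Q_j$. Poincaré's inequality for a cube with such a hole gives

$$
\int_{Q_j}|u_0|^2dx'\le C\ell^{d-1}r^{3-d}|\ln r|\int_{Q_j}|\nabla_{x'}u_0|^2dx'=Ch^2|\ln r|\int_{Q_j}|\nabla_{x'}(\phi-u_0)|^2dx'.
$$

Let $\Sigma=\bigcup_jQ_j\times(0,h/2)$. Since $\phi-u_0$ vanishes for $x_d<0$, we also have $\int_\Sigma|\phi-u_0|^2\le h^2\|\nabla(\phi-u_0)\|^2$. Hence

$$
c_kh^3\le\int_\Sigma|\phi|^2\le Ch^2|\ln r|\,\|\nabla(\phi-u_0)\|^2 .
$$

With (6.1) and (6.3), this gives $[\phi-u_0]_r^2\ge c_kr^\tau|\ln r|^{-2}$. Since $[\phi]_r^2\le C_kr$, $\tau<1$ and $\|F_k\|\le C_k$, estimate (6.2) holds once each $r_k$ is small enough.

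*Part 3.* Put $s=d-2+\tau$ and $\lambda=2^{-d/s}<\frac12$. Let $K\subset[0,1]^d$ be the Cantor set obtained by keeping, at each step, the $2^d$ corner cubes of ratio $\lambda$. Let $\Omega=B\setminus K$ for a large ball $B$.

This is a John domain. From a point in a gap of one of the cubes, move to the mid-plane of that gap and then to the centre of the cube. By self-similarity, the centre of a cube of side $\lambda^n$ is joined to the centre of its parent by a curve of length at most $C\lambda^n$ that stays at distance at least $c\lambda^n$ from $K$. Points outside $[0,1]^d$ are first moved away from that cube and from $\partial B$.

Take $\phi=W_\eta$, where $\eta=1$ near $[0,1]^d$ and $\eta$ is supported in a sufficiently small neighbourhood of this cube. The set $K$ has dimension $s>d-2$ and hence positive capacity. Thus $\phi\notin V$, and $\|\nabla(\phi-u_0)\|>0$.

For $r=\lambda^n$, let $x_j+[0,r]^d$ be the $r^{-s}$ cubes of generation $n$, and put $y=\sum_j\phi((x-x_j)/r)$. The summands have disjoint supports and $\phi-y$ vanishes near $K$, so $\phi-y\in V$. Also

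$$
\|\nabla y\|^2+r^{-2}\|y\|^2\le Cr^{d-2-s}=Cr^{-\tau}.
$$

Lemma 6.2 and $[\phi]_r\le Cr$ give $[u_0]_r^2\ge cr^\tau$ for large $n$. This implies (6.2). ∎
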